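\documentclass{article}
\usepackage{amssymb,amsmath,amsthm,a4wide}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem*{question}{Question}

\DeclareMathOperator{\KP}{K}
\DeclareMathOperator{\E}{E}
\DeclareMathOperator{\D}{D}
\DeclareMathOperator{\B}{B}
\DeclareMathOperator{\Km}{Km}
\DeclareMathOperator{\KM}{KM}
\newcommand{\Ds}{\D_{\mathrm{st}}}
\newcommand{\Bs}{\B_{\mathrm{st}}}
\newcommand{\cnd}{\mskip 1mu|\mskip 1mu}
\newcommand{\cF}{\mathcal{F}}
\let\le=\leqslant
\let\ge=\geqslant
\let\eps=\varepsilon

\title{The Algorithmic Information Distance Is Not a Metric}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Bennett, G\'acs, Li, Vit\'anyi and Zurek measured the distance between two strings by the length of a shortest self-delimiting program that turns each of them into the other. We prove that this distance does not satisfy the triangle inequality with $O(1)$ precision. On $n$-bit strings the largest violation is $(1+o(1))\log\log n$, and a violation of this size is caused by flipping a single bit. The inequality also fails for the three other variants of the distance defined by Bauwens. In the positive direction, we show that the distance of a set $S\subseteq\{0,1\}^n$ equals $\max_{x\in S}\KP(S\cnd x)+O(\log\#S)$ as soon as this maximum is at least $1.01\log n$. These results answer two questions of Bauwens and part of a third. Finally, we return to the problem from which the method originates. We show that monotone complexity can exceed a priori complexity by $(1-o(1))$ times the logarithm of the latter, which matches the classical upper bound and gives a short proof of the G\'acs--Day theorem.
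\end{abstract}

\section{Introduction}

The conditional Kolmogorov complexity of $x$ given $y$ is the length of a shortest program that prints $x$ on input $y$. In the prefix version $\KP(x\cnd y)$, programs have to be self-delimiting. The reward for this restriction is that programs can be concatenated, so that $\KP(z\cnd x)\le\KP(y\cnd x)+\KP(z\cnd y)+O(1)$. See~\cite{usv} for background.

Bennett, G\'acs, Li, Vit\'anyi and Zurek~\cite{bglvz} defined the \emph{information distance} $\D(x,y)$ as the length of a shortest self-delimiting program that maps $x$ to $y$ and $y$ to $x$. They proved that it differs from
\[
 \E(x,y)=\max\{\KP(x\cnd y),\KP(y\cnd x)\}
\]
by $O(\log\E(x,y))$. The function $\E$ satisfies the triangle inequality with $O(1)$ precision, so it becomes a metric when a constant is added and the diagonal is set to zero. Is the same true for $\D$?

Section V of~\cite{bglvz} asserts that it is: the distance is identified with the length of a shortest reversible program, and such programs are concatenated. A positive answer would also follow from the equality $\D=\E+O(1)$ claimed in~\cite{mahmud}. Bauwens~\cite{bauwens} refuted this equality, but proved that it does hold for $n$-bit strings with $\E(x,y)\ge1.01\log n$. He distinguished four prefix versions of the distance, and asked which of them coincide and which satisfy the triangle inequality. Our main result is that none of them satisfies it.

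\begin{theorem}\label{th:main}
For all large $n$ there exist $n$-bit strings $x,y,z$ such that $x$ and $y$ differ only in the first bit, $\D(x,z)\le\log n$, and
\[
 \D(x,z)\;\ge\;\D(x,y)+\D(y,z)+\log\log n-\log\log\log n-O(1).
\]
\end{theorem}

\noindent
The leading term is optimal, both as a function of the length and as a function of the distance, see proposition~\ref{prop:upper}. Thus the triangle inequality needs the error term $(1-o(1))\log\D(x,z)$, and self-delimiting programs do not remove it.

In the \emph{bipartite} versions of the distance, the program is told in which direction it has to work. These versions are insensitive to flipping the first bit, and the proof of theorem~\ref{th:main} shows that they can be smaller than the other two by $(1-o(1))\log\log n$. One might hope that they give the right definition. A different argument shows that they are not metrics either.

\begin{theorem}\label{th:all}
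For every $k$ there exist strings $x,y,z$ such that $d(x,z)\ge d(x,y)+d(y,z)+k$ for each of the four prefix information distances $d$.
\end{theorem}

The next result shows that such effects are confined to small distances, even for sets of strings. For a finite set $S$, let $\D(S)$ be the length of a shortest self-delimiting program that prints $S$ given any of its elements, and let $\E(S)=\max_{x\in S}\KP(S\cnd x)$.

\begin{theorem}\label{th:sets}
If $S\subseteq\{0,1\}^n$ has $s\ge2$ elements and $\E(S)\ge1.01\log n$, then $\D(S)=\E(S)+O(\log s)$.
\end{theorem}

\noindent
The analogue for plain complexity is due to Vit\'anyi~\cite{vitanyi}. Bauwens proved the prefix statement for $\E(S)\ge(5s)^s\log n$ and asked whether $1.01\log(ns)$ is enough.

\bigskip
\noindent
Up to a constant factor, $2^{-\E(x,y)}$ is the probability that a random program exchanges $x$ and $y$~\cite[section 4.2]{bauwens}. So theorem~\ref{th:main} implies that program length can exceed the negative logarithm of probability by a term logarithmic in these quantities. The oldest question of this kind compares monotone complexity $\Km$ with a priori complexity $\KM$. It is known that
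\[
 \Km(x)-\KM(x)\le\log\KM(x)+O(\log\log\KM(x)),
\]
see~\cite{gacs}. Levin~\cite{levin} conjectured that the difference is bounded, G\'acs~\cite{gacs} disproved this, and Day~\cite{day} showed that it reaches $(1-o(1))\log\log|x|$ on binary strings. In terms of the complexity, Day's statement gives a doubly logarithmic gap. We show that the upper bound is attained.

\begin{theorem}\label{th:monotone}
For all large $m$ there exists a binary string $x$ with $\KM(x)\le m$, $|x|\le2^m$ and
\[
 \Km(x)-\KM(x)\;\ge\;\log m-3\log\log m-O(1).
\]
\end{theorem}

\noindent
In terms of the length, this only recovers Day's bound, but the proof takes less than a page.

\bigskip
\noindent
Each theorem is derived from a game in which Alice requests intervals and Bob allocates them. Measuring Bob's used space at increasingly coarse scales is an idea of G\'acs~\cite{gacs}, and spreading it by means of stars comes from~\cite{bauwens}. The new difficulty in theorems~\ref{th:main} and~\ref{th:all} is that Alice must build a machine as well. She has to fragment Bob's space without fragmenting her own.

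Section~\ref{sec:defs} contains the definitions and the upper bounds. Sections~\ref{sec:main}--\ref{sec:monotone} prove the four theorems and can be read independently. Section~\ref{sec:open} lists what remains open.

\section{Prefix complexity and the triangle inequality}\label{sec:defs}

\subsection{The four distances}

Two strings are \emph{compatible} if one is a prefix of the other. A \emph{machine} is a partial computable function $U(p,x)$. It is \emph{prefix-free} if for each $x$, the programs $p$ for which $U(p,x)$ is defined are pairwise incompatible. It is \emph{prefix-stable} if $U(p,x)=y$ implies $U(p',x)=y$ for all extensions $p'$ of $p$. Consider
\[
 \min\{|p| : U(p,x)=y\text{ and }U'(p,y)=x\}.
\]
For an optimal pair of prefix-free machines we denote this by $\B(x,y)$, and for an optimal pair of prefix-stable machines by $\Bs(x,y)$. These are the bipartite distances. Under the restriction $U=U'$ we obtain $\D(x,y)$ and $\Ds(x,y)$. Up to additive constants, see~\cite[section 4.1]{bauwens},
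\[
 \E\le\Bs\le\B\le\D\qquad\text{and}\qquad\Bs\le\Ds\le\D.
\]

Why does concatenation not prove the triangle inequality? Suppose that $p$ exchanges $x$ and $y$, and $q$ exchanges $y$ and $z$. Given $x$, we can find the end of $p$ in $pq$. Given $z$, we may be unable to do so, because the place where a program ends depends on its input.

\subsection{Upper bounds}

For an $s$-element set with $s\ge2$, and $e=\E(S)+2$, we have
\begin{equation}\label{eq:greedy}
 \D(S)\le e+\log e+2\log\log e+O(\log s).
\end{equation}
This is the coloring argument of~\cite{bglvz,vitanyi}. The $s$-element sets with $\E(S)\le e$ can be enumerated, and each string belongs to at most $2^e$ of them. Color them greedily with $s2^e$ colors so that intersecting sets get different colors. A program consists of prefix-free codes of $s$ and $e$, followed by the color.

\begin{proposition}\label{prop:upper}
Let $d$ be one of the four distances, and let $e=\E(x,z)+2$. Then
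\[
 d(x,z)-d(x,y)-d(y,z)\le\log e+2\log\log e+O(1).
\]
For $n$-bit strings, the left side is at most $\log\log n+2\log\log\log n+O(1)$.
\end{proposition}

\begin{proof}
By the triangle inequality for $\E$, the left side is at most $\D(x,z)-\E(x,z)+O(1)$. Apply~\eqref{eq:greedy} to $\{x,z\}$. For $n$-bit strings with $\E(x,z)\ge1.01\log n$, this difference is $O(1)$ by~\cite[theorem 1.1]{bauwens}, or by theorem~\ref{th:sets}.
\end{proof}

\subsection{Cells and shadows}

In the lower bounds Bob's space is the interval $[0,h)$, where $h=2^k$ and $k\ge1$. We write $\lambda$ for Lebesgue measure. For an integer $m\ge0$, an \emph{$m$-cell} is a subinterval $[t2^{-m},(t+1)2^{-m})$ with integer $t$. Programs of length $m+k$ correspond to $m$-cells, and incompatible programs correspond to disjoint cells.

The \emph{$m$-shadow} of a collection of cells is the union of all $m$-cells that intersect a member of the collection. It grows when $m$ decreases. An $m$-cell that is disjoint from the collection is disjoint from its $m$-shadow.

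\section{Proof of theorem~\ref{th:main}}\label{sec:main}

\subsection{A game that implies the theorem}

The game is played on a finite set of vertices. In each turn, Alice draws an arrow $u\to v$ between two distinct vertices that are not yet joined, and labels it with a string $p$. The labels of the arrows leaving a vertex must be pairwise incompatible, and so must the labels of the arrows entering a vertex. Bob replies with a $|p|$-cell in $[0,h)$, which is received by both $u$ and $v$. All cells received by a vertex must be pairwise disjoint. Alice wins if Bob cannot reply.

Thus Alice has two spaces of measure $1$ at each vertex, and Bob has one space of measure $h$.

\begin{proposition}\label{prop:alice}
Alice has a winning strategy, computable from $h$, that uses $2^{2^{O(h\log h)}}$ vertices and labels of length $O(h\log h)$.
\end{proposition}

\begin{proof}[Proof of theorem~\ref{th:main}]
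Let $k=\lfloor\log\log n-\log\log\log n\rfloor-c$. For a large constant $c$, the strategy for $h=2^k$ needs at most $2^{n-1}$ vertices and labels of length at most $\frac12\log n$. Use the $(n-1)$-bit strings as vertices. For each arrow $u\to v$ with label $p$, set
\[
 V(p,1u)=0v\qquad\text{and}\qquad V(p,0v)=1u.
\]
Bob searches for a program of length $|p|+k$ that exchanges $0u$ and $0v$ on the optimal prefix-stable machine, and replies with its cell. This is legal, because programs that give different outputs on the same input are incompatible.

The plays are computable uniformly in $n$, so by Alice's rules $V$ is a prefix-free machine. Since Alice wins, Bob's search does not terminate for some arrow. For this arrow let $x=0u$, $y=1u$ and $z=0v$. Then
\[
 \D(x,y)=O(1),\qquad\D(y,z)\le|p|+O(1),\qquad\Ds(x,z)>|p|+k.
\]
This gives the required inequality for $\D$, and also for $\Ds$. Moreover, $\B(x,z)\le\D(y,z)+O(1)$. Hence $\Ds(x,z)-\B(x,z)\ge k-O(1)$, and~\eqref{eq:greedy} gives $\D(x,z)\le\log n$ for large $n$.
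\end{proof}

\subsection{How Alice wins}

Alice produces vertices with larger and larger shadows, using only incoming arrows. Such a vertex can then be the center of a star of outgoing arrows, and Bob has to reply outside its shadow. The point is to make the centers out of copies of the leaves. Whatever the leaves have collected is then inherited by the next generation of centers.

A \emph{crowd} is a set of vertices that have no outgoing arrows, and that have received the same labels with the same cells. Its shadows are those of any of its members. Initially all vertices form a crowd. Let
\[
 J=4h+1,\qquad\ell_j=(J-j)\log(16h^2)\quad\text{for }j=0,\dots,J.
\]
We define procedures $0,\dots,J$. Procedure $j$ is applied to a crowd. It returns a subset that is again a crowd and whose $\ell_j$-shadow has measure at least $j/4$. Since $J/4>h$, Bob must fail during procedure $J$. Procedure $0$ does nothing.

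\medskip
\noindent
\emph{Procedure $j+1$ on a crowd $C$.} The set $C$ is replaced by subsets along the way, and $S$ always denotes the $\ell_{j+1}$-shadow of the current $C$.
\begin{enumerate}
\item Apply procedure $j$ to one half of $C$. Let $C'$ be the result and $T$ its $\ell_j$-shadow. Replace $C$ by $\#C'$ vertices of the other half.
\item If $\lambda(S\setminus T)\ge1/4$, return $C'$.
\item Otherwise, play the following round until $\lambda(S\setminus T)\ge1/2$, and then go back to step 1.

Split $C$ into groups of size $2^{\ell_j}$. For each group take an unused center from $C'$. For each $\ell_j$-bit label that is incompatible with the labels of $C$, draw an arrow with this label from the center to its own member of the group. In each group select a member whose new cell lies outside $S$. Replace $C$ by a set of selected vertices with the same new label and the same new cell.
\end{enumerate}
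\emph{End of the procedure.}

\medskip
\noindent
First consider step 2. The vertices of $C'$ have all cells of $C$, so their $\ell_{j+1}$-shadow contains $S\cup T$. Its measure is at least $j/4+1/4$, as required.

Next we check that the rounds can be played. The arrows are legal, because before a star is drawn, neither its center nor its leaves have outgoing arrows. Each round adds an $\ell_{j+1}$-cell to $S$. So one call of procedure $j+1$ has at most $h2^{\ell_{j+1}}$ rounds, and the labels $p$ that it gives to $C$ satisfy
\[
 \sum_p2^{-|p|}\le h2^{\ell_{j+1}-\ell_j}=\frac1{16h}.
\]
All labels of $C$ come from the current call and the calls that enclose it. They have length at most $\ell_j$, and there are at most $J\le8h$ such calls. Hence at least half of the $\ell_j$-bit labels are available. The cells of a star are pairwise disjoint and avoid $T$, and their total measure is at least $1/2>\lambda(S\setminus T)$. One of them is therefore not contained in $S$, and then it is disjoint from $S$.

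It remains to count vertices. Each execution of step 3 increases $\lambda(S)$ by more than $1/4$, so step 1 is executed at most $4h+1$ times. In a round there are at most $h2^{2\ell_j}$ pairs of a label and a cell, so we can keep exactly a fraction $1/(h2^{3\ell_j})$ of $C$. In particular, the numbers of centers in successive rounds sum to at most $\#C'$. If procedure $j$ keeps at least a fraction $2^{-f_j}$ of its crowd, we can take $f_0=0$ and
\[
 f_{j+1}=(4h+1)(f_j+1)+h2^{\ell_0}(k+3\ell_0).
\]
As $\ell_0=O(h\log h)$, we get $f_J\le2^{O(h\log h)}$. Starting from $2^{f_J}$ vertices, all sizes are powers of two and no crowd becomes empty. This proves proposition~\ref{prop:alice}.

\section{Proof of theorem~\ref{th:all}}\label{sec:all}

\subsection{A game that implies the theorem}

Now there are infinitely many left and right vertices. A label is \emph{free} at a vertex if it is incompatible with all labels that this vertex has used. Alice's move is a \emph{star}. She chooses a right vertex $z$ with a free label $q$, and distinct left vertices $x_1,\dots,x_t$, not yet joined to $z$, with free labels $p_1,\dots,p_t$. The labels $p_i$ must be pairwise incompatible. For each $i$, Bob replies with a $(|p_i|+|q|)$-cell in $[0,h)$, which is received by $x_i$ and $z$. Again the cells received by a vertex must be pairwise disjoint.

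Suppose Alice has a strategy, computable from $h$, against which Bob cannot reply forever. Play the games for all $h=2^k$ on disjoint sets of strings. For each star take a new string $y$. Let the program $0p_i$ exchange $x_i$ and $y$, and let $1q$ exchange $y$ and $z$. This defines one prefix-free machine for all games, so
\[
 \D(x_i,y)+\D(y,z)\le|p_i|+|q|+O(1).
\]
Bob replies with programs of length $|p_i|+|q|+k$ for the pair of machines that defines $\Bs$. In each game some search does not terminate, and then $\Bs(x_i,z)\ge\D(x_i,y)+\D(y,z)+k-O(1)$. Since $\Bs$ is the smallest distance and $\D$ the largest, the theorem follows.

\subsection{A strategy that tries everything}

The \emph{state} of a vertex consists of its side and the finite set of pairs (label, cell) that it has received. A \emph{pattern} describes a star by listing the states and labels of its vertices. It has one \emph{seat} for each vertex, and each seat has a queue.

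Fix a computable list in which each seat of each pattern occurs infinitely often. The $t$-th vertex that enters a given state joins the queue of the $t$-th seat if that seat requires this state, and is abandoned otherwise. Alice goes through the patterns, visiting each infinitely often. At each visit she introduces a new left and a new right vertex. Then she plays the pattern if its seats can be filled from their queues so that no left vertex is already joined to the right one.

Assume that Bob replies forever. Call a state \emph{frequent} if infinitely many vertices enter it. The two empty states are frequent.

\begin{lemma}\label{lem:closed}
If all states in a pattern are frequent, then it has a legal reply after which all states are frequent.
\end{lemma}

\begin{proof}
The pattern is played infinitely often. Otherwise all its queues would grow without bound, while a waiting right vertex has only finitely many neighbors. One of the finitely many possible replies is given infinitely often, and no vertex enters a state twice.
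\end{proof}

\subsection{Why Bob cannot reply forever}

Write $S_m(x)$ for the $m$-shadow of a state $x$. Call a number $a\ge0$ \emph{reachable} if for all $j\ge0$ and $\eta>0$, there are arbitrarily large $i$ with a frequent left state $x$ such that
\begin{equation}\label{eq:reach}
 \text{all but a fraction $\eta$ of the $i$-bit labels are free in $x$,}\qquad\text{and}\qquad\lambda(S_{i+j}(x))\ge a.
\end{equation}
The number $0$ is reachable, and no number above $h$ is. Let $\gamma=1/(16h)$ and $\delta=\gamma/32$. There is a reachable $a$ for which $a+\delta$ is not reachable. Fix $j$ and $\eta$ for which~\eqref{eq:reach} with $a+\delta$ is impossible for all large $i$. We may assume that $\eta$ is a power of two and $\eta\le1/4$. Let
\[
 r=2^{j+1}/\eta,\qquad b=\log(4r),
\]
and choose an integer $J\ge j$ with $(r/\delta)2^{j-J}\le\gamma$. All right labels below have length $J$.

Since left shadows can no longer be enlarged cheaply, Bob has few choices for each left label. The next lemma shows that, outside a small set, he is then forced to scatter the cells of a star.

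\begin{lemma}\label{lem:scatter}
For infinitely many $i$ there is a finite union of cells $K$ with $\lambda(K)\le2\delta$ and the following property. From every frequent right state with a free $J$-bit label $q$, a star with label $q$ leads to a frequent state whose new cells are $(i+b+J)$-cells, and their union $Z$ satisfies
\[
 \lambda(Z)\ge2^{-J-1}\qquad\text{and}\qquad\lambda\big(I\cap(Z\setminus K)\big)\le\gamma\lambda(I)\quad\text{for every $(i+j)$-cell $I$.}
\]
\end{lemma}

\begin{proof}
Since $a$ is reachable, for arbitrarily large $i$ there is a frequent left state in which all but a fraction $\eta/2$ of the $i$-bit labels are free, and whose $(i+b+J)$-shadow $W$ has measure at least $a$. We refer to $(i+j)$-cells as \emph{blocks}.

Let $u$ be a free $i$-bit label of a frequent left state $x$. A \emph{$u$-extension} of $x$ is a frequent state obtained by adding zero or more pairs $(p,I)$, where the $p$ are $(i+b)$-bit extensions of $u$, and the $I$ are $(i+b+J)$-cells in distinct blocks outside $S_{i+j}(x)$.

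Starting from the above state, pass to an extension with at least $r$ new pairs, for any $u$, as long as this is possible. Each step uses up one $i$-bit label and increases the $(i+j)$-shadow by at least $r2^{-i-j}$. After $\eta2^{i-1}$ steps, \eqref{eq:reach} would hold with $a+1$. So the process stops earlier, in a state $x$ with $\lambda(S_{i+j}(x))<a+\delta$.

For each free $i$-bit label $u$ of $x$, let $x_u$ be a $u$-extension with the largest number of new pairs. Let $P_u$ be the set of their blocks, so that $\#P_u<r$. Call a block \emph{popular} if it belongs to more than $r/\delta$ of the sets $P_u$. There are at most $\delta2^i$ popular blocks. Let $K$ be their union together with $S_{i+j}(x)\setminus W$. Then $\lambda(K)\le2\delta$.

Consider the pattern with the given right state and label, and with one left seat in state $x_u$ for each $u$ as above and each $(i+b)$-bit extension of $u$ that is free in $x_u$. It has at least $(3/4)^22^{i+b}$ left seats. Take the reply from lemma~\ref{lem:closed}. Its cells have total measure at least $2^{-J-1}$.

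A cell given to $x_u$ avoids $W$. By the maximality of $x_u$, it lies in $S_{i+j}(x)$ or in a block of $P_u$. So if it is not contained in $K$, it lies in a block of $P_u$ that is not popular. A block contains at most $(r/\delta)2^b$ such cells, and they fill at most a fraction $(r/\delta)2^{j-J}\le\gamma$ of it.
\end{proof}

The sets $K$ depend on $i$, and we first align them. Choose values $i_1<i_2<\dots$ from the lemma, with sets $K_1,K_2,\dots$, and write $m_t=i_t+b+J$ and $m_0=0$. By a diagonal argument we may assume that for every cell $I$, the density $\lambda(K_t\cap I)/\lambda(I)$ converges to a limit $f(I)$. After passing to a further subsequence, $i_t\ge m_{t-1}$ for all $t$, and the density of $K_t$ in every $m_{t-1}$-cell is within $\gamma/2$ of its limit.

Let $H$ be the union of all cells $I$ with $f(I)\ge\gamma/2$. The maximal such cells are disjoint, and $\sum f(I)\lambda(I)\le2\delta$ for every finite family of disjoint cells. Hence $\lambda(H)\le4\delta/\gamma=1/8$. In an $m_{t-1}$-cell that is not contained in $H$, the density of $K_t$ is at most $\gamma$. So a star given by lemma~\ref{lem:scatter} for $i_t$ fills at most a fraction $2\gamma$ of this cell.

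Now start with the empty right state $z$, and let $t$ decrease from $(8h+1)2^J$ to $1$. If
\[
 \lambda\big(S_{m_{t-1}}(z)\setminus S_{m_t}(z)\big)>2^{-J-3},
\]
skip this value of $t$. Otherwise update $z$ by lemma~\ref{lem:scatter} for $i_t$, using a new label $q$, and let $Z_t$ be the union of the new cells. Stop after $2^J$ stars. The set $S_{m_t}(z)$ only grows during this process, so there are at most $8h2^J$ skips, and all $2^J$ stars are made.

Consider one star and the state $z$ just before it. The set $Z_t$ avoids $S_{m_t}(z)$, so its part inside $S_{m_{t-1}}(z)$ has measure at most $2^{-J-3}$. The rest lies in $m_{t-1}$-cells that this star adds to the shadow. Over all stars, these added cells are pairwise disjoint and have total measure at most $h$. Each of them is contained in $H$ or is filled by $Z_t$ to a fraction at most $2\gamma$. The sets $Z_t$ are pairwise disjoint, and therefore
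\[
 \tfrac12\;\le\;\sum_t\lambda(Z_t)\;\le\;\tfrac18+\lambda(H)+2\gamma h\;\le\;\tfrac38.
\]
This contradiction shows that Alice wins, and theorem~\ref{th:all} is proven.

\section{Proof of theorem~\ref{th:sets}}\label{sec:sets}

\subsection{A game that implies the theorem}

We use the game from~\cite[section 7.2]{bauwens}. Its parameters are $n$, $s\ge2$, and a list of $m\ge2$ sizes, which are negative powers of two. Let $d=2^{-15}s^{-2}$. Alice makes requests $(S,\eps)$, where $S$ consists of $s$ strings of length $n$ and $\eps$ is in the list. For each string, the requests containing it must have total size at most $d$. Bob replies to each request with a cell of length $\eps$ in $[0,1)$. Requests with intersecting sets must get disjoint cells.

\begin{proposition}\label{prop:bob}
There is a constant $c$ such that Bob has a uniformly computable strategy that answers all requests, provided that all sizes are at most $1/(nm^{cs^4})$.
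\end{proposition}

\begin{proof}[Proof of theorem~\ref{th:sets}]
Only the upper bound on $\D(S)$ needs a proof. Fix $m$ and consider the integers $e$ with $\log n+cs^4\log m\le e\le m$. Whenever Alice discovers that $\E(S)\le e$, she requests for $S$ the largest power of two not exceeding $d2^{-e-1}$. This is legal by Kraft's inequality. Bob's cells define a prefix-free machine. After prepending a code of $s$, we obtain $\D(S)\le\E(S)+O(\log s)$ whenever $\E(S)$ is in the above range, provided that $m$ is a fixed computable function of $n$ and $s$.

We use this twice. First take $m=O(ns)$ larger than all values $\E(S)$. This leaves only values up to some $m'=O(s^4\log(ns))$. Then take $m=m'$. In the remaining case,
\[
 1.01\log n\le\E(S)<\log n+cs^4\log m'.
\]
This implies $\log n\le s^{O(1)}$ and hence $\E(S)\le s^{O(1)}$, so~\eqref{eq:greedy} suffices.
\end{proof}

\subsection{How Bob wins}

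As in~\cite{bauwens}, strings that often appear together are grouped, each group gets a random region, and a request is placed in the intersection of the regions of its groups. We choose the grouping in one step, with regions whose measure depends only on the size of the group. This avoids the recursion that causes the factor $(5s)^s$.

\medskip
\noindent
\emph{Regions.} Let $\kappa=m2^{10s}$, $\beta=1/(512s)$ and $\rho_t=\kappa^{-t^2}$. For each size $\eps$ and each set $T$ of $t$ strings, $1\le t\le s$, Bob prepares a list of $\kappa^{s^2}$ subsets of $[0,1)$, called the \emph{regions} of $(T,\eps)$. Each of them has \emph{weight} $\rho_t$. The total number of regions is $G\le2^{ns}m\kappa^{s^2}$. For a family $\cF$ of regions, let $I(\cF)$ be their intersection and $\rho(\cF)$ the product of their weights. We require
\begin{equation}\label{eq:indep}
 \tfrac12\rho(\cF)\le\lambda(I(\cF))\le2\rho(\cF)\qquad\text{whenever }1\le\#\cF\le2s.
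\end{equation}
To achieve this, cut $[0,1)$ into $\ell$ equal blocks, and put each block in each region independently, with probability equal to the weight. By the Chernoff bound, \eqref{eq:indep} fails with probability at most $2G^{2s}\exp(-\ell\kappa^{-2s^3}/8)$. This is below $1$ for a power of two $\ell\le nm^{O(s^4)}$, and suitable regions can be found by exhaustive search. For large $c$, every size satisfies
\begin{equation}\label{eq:small}
 \eps\le1/\ell\qquad\text{and}\qquad\eps(s+1)\log G\le\beta\kappa^{-s^3}.
\end{equation}

\medskip
\noindent
\emph{Choice of regions.} Call $T$ \emph{heavy} for $\eps$ if it is a singleton, or if the earlier requests $(S',\eps)$ with $S'\supseteq T$ have total size at least $2^s\rho_{\#T}$. A region is \emph{exhausted} if the requests that used it have total size at least $\beta$ times its weight.

Given a request $(S,\eps)$, Bob partitions $S$ into as few heavy sets as possible. For each part $T$ he uses the first region of $(T,\eps)$ that is not exhausted. One exists because $d<\beta$. Let $\cF$ be the family of these regions.

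For each string $u$, the regions used so far by sets containing $u$ have total weight at most
\begin{equation}\label{eq:weight}
 d/\beta+m/\kappa+d\le1/(16s).
\end{equation}
The first term accounts for exhausted regions, and the second for the other regions of $\{u\}$. The third accounts for the other regions of larger heavy sets, since each request contributes to at most $2^s$ sets.

\medskip
\noindent
\emph{Choice of the cell.} A cell of length $\eps$ in $I(\cF)$ is \emph{good} if
\begin{itemize}
\item[(a)] it avoids all regions outside $\cF$ that have been used by sets intersecting $S$, and
\item[(b)] it was not given to an earlier request that used a region in $\cF$.
\end{itemize}
A good cell is a legal reply, because all requests that use the same region have the same size.

Bob chooses among the good cells by the method of pessimistic estimators~\cite{raghavan}. For each family $\cF'$ of at most $s$ regions and each $R\in\cF'$, he keeps two counters, initially zero, which change only on requests that use $R$. The counter $N(R,\cF')$ increases by $1$ if the reply lies in $I(\cF')$. The counter $\mu(R,\cF')$ increases by the fraction of good cells that lie in $I(\cF')$. Since $1+t\le\exp(t)$, a uniformly random good cell does not increase $\sum2^N\exp(-\mu)$ in expectation. Bob takes a good cell that does not increase this sum. He can find one effectively: either all good cells leave all counters unchanged, or some good cell decreases the sum strictly. Hence at all times
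\begin{equation}\label{eq:count}
 N(R,\cF')\le2\mu(R,\cF')+(s+1)\log G.
\end{equation}

\medskip
\noindent
\emph{Good cells exist.} We prove by induction on time that the good cells have total measure at least $\rho(\cF)/4$. By~\eqref{eq:indep} and~\eqref{eq:weight}, condition (a) excludes measure at most $\rho(\cF)/8$.

For (b), fix $R\in\cF$. By~\eqref{eq:indep} and the induction hypothesis, an earlier request with family $\cF'\ni R$ contributed at most
\[
 \frac{2\rho(\cF\cup\cF')}{\rho(\cF')/4}=\frac{8\rho(\cF)}{\rho(\cF\cap\cF')}
\]
to $\mu(R,\cF)$. We group these requests by $\mathcal C=\cF\cap\cF'$. If $\mathcal C=\{R\}$, their total size is below $\beta\rho(\mathcal C)$, because $R$ is not exhausted. Otherwise they all contain the union of the parts of $S$ that correspond to $\mathcal C$. By the minimality of the partition, this union is not heavy. If these parts have $t_1,t_2,\dots$ elements, the total size of the requests is therefore below
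\[
 2^s\kappa^{-(t_1+t_2+\cdots)^2}\le2^s\kappa^{-2}\rho(\mathcal C).
\]
Summing over the at most $2^s$ families $\mathcal C$, we get
\[
 \eps\mu(R,\cF)\le8\rho(\cF)(\beta+4^s\kappa^{-2})\le16\beta\rho(\cF).
\]
By~\eqref{eq:count} and~\eqref{eq:small}, $\eps N(R,\cF)\le33\beta\rho(\cF)$. So (b) excludes measure at most $33s\beta\rho(\cF)\le\rho(\cF)/8$. As $\lambda(I(\cF))\ge\rho(\cF)/2$, this completes the induction and the proof of proposition~\ref{prop:bob}.

\section{Proof of theorem~\ref{th:monotone}}\label{sec:monotone}

\subsection{A game that implies the theorem}

A \emph{monotone machine} is an enumerable set of pairs (program, output) in which compatible programs have compatible outputs. For an optimal such machine, $\Km(x)$ is the length of a shortest program with an output that extends $x$. A \emph{semimeasure} is a nonnegative function on strings with $a(x)\ge a(x0)+a(x1)$ and value at most $1$ at the empty string. The function $\KM$ is the negative logarithm of a lower semicomputable semimeasure that is maximal up to a constant factor. See~\cite[chapter 5]{usv}.

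The game is essentially that of~\cite{gacs}. Alice places weights on strings, at most $1$ in total. Let $a(x)$ be the total weight on $x$ and its extensions. After each of her moves, Bob gives finitely many half-open subintervals of $[0,h)$ to strings, so that every $x$ with $a(x)>0$ has an interval of length at least $a(x)$. Intervals of incompatible strings must be disjoint. Let $M(v)$ be the union of the intervals of $v$ and its extensions, and let $T=16h$.

\begin{lemma}\label{lem:search}
Let $j\le8h+1$, let $v$ be a string, and let $\eps>0$ be rational. Alice can force $\lambda(M(v))\ge j\eps/8$ by placing total weight $\eps$, in portions $\eps T^{-j}$, on extensions of $v$ of length at most $|v|+j2^T$. Her strategy is computable.
\end{lemma}

\begin{proof}[Proof of theorem~\ref{th:monotone}]
For each $h=2^k$, Alice uses the lemma with $j=8h+1$, $\eps=1$ and the empty string. Bob replies with cells of programs of the optimal monotone machine. Since $j/8>h$, he eventually waits forever for a program for some $x$. For the final weights $a_k$ of this game,
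\[
 \Km(x)>k-\log a_k(x),\qquad a_k(x)\ge T^{-8h-1},\qquad|x|\le2^{O(h)}.
\]
The function $\sum_ka_k/(k(k+1))$ is a lower semicomputable semimeasure. Hence $\KM(x)\le-\log a_k(x)+2\log k+O(1)$. It follows that $\KM(x)=O(k2^k)$ and $\Km(x)-\KM(x)\ge k-2\log k-O(1)$. Take $k=\lfloor\log m-\log\log m\rfloor-c$ for a large constant $c$.
\end{proof}

\subsection{How Alice wins}

Alice plays in side branches $v0^i1$ of a long path. Only after seeing Bob's intervals for a branch does she decide whether it will extend a target string $v0^\theta$. She keeps this freedom by a binary search on $\theta$, like the standard adversary for learning a threshold online~\cite{littlestone}.

\begin{proof}[Proof of lemma~\ref{lem:search}]
For $j=0$, Alice puts the weight on $v$. Assume the lemma for some $j\le8h$. She maintains a range of candidates for $\theta$, initially $\{0,\dots,2^T-1\}$, and plays $T$ rounds.

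In a round, let $i$ be the largest element of the lower half of the range. She plays the strategy for $j$ at $v0^i1$ with weight $\eps/T$, and \emph{paints} a finite union of half-open intervals in $M(v0^i1)$ of measure exactly $j\eps/(8T)$. Then she either \emph{keeps} the branch and continues with the lower half of the range, or \emph{drops} it and continues with the upper half. Different rounds use different $i$, so the painted sets are disjoint and have total measure $j\eps/8$. For the final $\theta$, the kept branches extend $x=v0^\theta$, and the dropped ones are incompatible with $x$.

Cut the real line into consecutive \emph{blocks} of length $\eps/4$. A block is \emph{spoiled} if it meets the paint of a dropped branch. Alice drops the current branch exactly when some unspoiled block has become more than half painted. This spoils all such blocks. So after each round, every unspoiled block is at most half painted.

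Each drop spoils a new block that contains more than $\eps/8$ of paint. Hence there are at most $j\le T/2$ drops, and $a(x)\ge\eps/2$. Bob's interval for $x$ then contains a whole block. This block is unspoiled, because the interval avoids the intervals of the dropped branches. So $M(v)$ contains all the paint and an unpainted set of measure at least $\eps/8$. This gives $\lambda(M(v))\ge(j+1)\eps/8$.
\end{proof}

\section{Open questions}\label{sec:open}

Section~\ref{sec:main} separates both bipartite distances from both non-bipartite ones. We were not able to settle the rest of Bauwens's question about the four versions.

\begin{question}
Is $\D=\Ds+O(1)$? Is $\B=\Bs+O(1)$?
\end{question}

\noindent
For $\D$ and $\Ds$ the largest violation of the triangle inequality on $n$-bit strings is $(1+o(1))\log\log n$. The proof of theorem~\ref{th:all} passes to subsequences and gives no rate.

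\begin{question}
How large can the violation be for the bipartite distances on $n$-bit strings?
\end{question}

\begin{thebibliography}{10}

\bibitem{bauwens}
B.~Bauwens. Precise expression for the algorithmic information distance. arXiv:2009.00469, 2020.

\bibitem{bglvz}
C.~H. Bennett, P.~G\'acs, M.~Li, P.~M.~B. Vit\'anyi and W.~H. Zurek. Information distance. \emph{IEEE Transactions on Information Theory}, 44(4):1407--1423, 1998.

\bibitem{day}
A.~R. Day. Increasing the gap between descriptional complexity and algorithmic probability. \emph{Transactions of the American Mathematical Society}, 363(10):5577--5604, 2011.

\bibitem{gacs}
P.~G\'acs. On the relation between descriptional complexity and algorithmic probability. \emph{Theoretical Computer Science}, 22:71--93, 1983.

\bibitem{levin}
L.~A. Levin. On the notion of a random sequence. \emph{Soviet Mathematics Doklady}, 14:1413--1416, 1973.

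\bibitem{littlestone}
N.~Littlestone. Learning quickly when irrelevant attributes abound: a new linear-threshold algorithm. \emph{Machine Learning}, 2:285--318, 1988.

\bibitem{mahmud}
M.~M.~H. Mahmud. On universal transfer learning. \emph{Theoretical Computer Science}, 410(19):1826--1846, 2009.

\bibitem{raghavan}
P.~Raghavan. Probabilistic construction of deterministic algorithms: approximating packing integer programs. \emph{Journal of Computer and System Sciences}, 37(2):130--143, 1988.

\bibitem{usv}
A.~Shen, V.~A. Uspensky and N.~Vereshchagin. \emph{Kolmogorov Complexity and Algorithmic Randomness}. American Mathematical Society, 2017.

\bibitem{vitanyi}
P.~M.~B. Vit\'anyi. Exact expression for information distance. \emph{IEEE Transactions on Information Theory}, 63(8):4725--4728, 2017.

\end{thebibliography}
\end{document}
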